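\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}{Proposition}
\newcommand{\OT}{\operatorname{OT}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Optimal transport from few Schr\"odinger bridges:\\ a square-root speedup using the entropy of a metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Large problems of optimal mass transport (OMT) are usually solved by passing repeatedly over the kernel of a Schr\"odinger bridge problem, which is too large to store. The basic measure of effort is the number of passes needed for accuracy $\eps$. Contraction in the Hilbert metric gives a bound exponential in $1/\eps$, a finer study of the same iteration gives $\eps^{-2}$, and the best known bound that is essentially independent of the number $n$ of points is $\eps^{-1}$. We prove that $\eps^{-1/2}$ passes suffice, up to logarithmic factors, for every bounded cost and all marginals. Each pass only draws $n$ particles from a Schr\"odinger bridge with prescribed potentials. The algorithm runs in polynomial time, stores about $n\eps^{-1/2}$ numbers, and returns a sparse plan together with a dual solution. The same bound follows for bipartite matching in a data stream. For a kernel with values in $[\alpha,\beta]$, the Schr\"odinger system is solved to any fixed accuracy in about $\sqrt{\log(\beta/\alpha)}$ passes. The proof rests on a convex barrier, the entropy of the metric that the dual slacks induce on the points.
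\end{abstract}

\begin{IEEEkeywords}
Optimal mass transport, Schr\"odinger bridges, displacement interpolation, finite metric spaces, streaming algorithms. AMS Classification: 49Q22, 90C08, 90C25, 68W27.
\end{IEEEkeywords}

\section{Introduction}
This paper asks how many times one must go through a table of transportation costs in order to compute a nearly optimal plan, and with it an interpolation between two distributions. With $n$ points the table has of order $n^2$ entries, so in large problems it is regenerated at every iteration instead of being stored. Our answer draws on three subjects: optimal mass transport, Schr\"odinger bridges, and the geometry of finite metric spaces. Throughout, $\tO$ hides polylogarithmic factors.

The first subject, {\em optimal mass transport} (OMT), has been a linear program since Kantorovich \cite{Vil}. If the whole table is held in memory, it can now be solved in time $n^{2+o(1)}$ \cite{CKL}. If the table can only be scanned, the known exact methods need a power of $n$ in passes. Examples are $n^{3/4+o(1)}$ passes for matching with memory $\tO(n)$ \cite{AJJST}, and $\tO(\sqrt n)$ passes with memory $\tO(n^{3/2})$ \cite{BSW}.

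The second subject, {\em Schr\"odinger bridges} \cite{Leo}, trades exactness for a number of passes that barely depends on $n$ \cite{Cut}. Chen, Georgiou and Pavon \cite{CGP} showed that the Fortet--Sinkhorn iteration for the Schr\"odinger system contracts the Hilbert metric (see \cite{FL} for matrices), and proposed it as a route to large-scale OMT. Their bound is exponential in the inverse diffusivity, hence in $1/\eps$ if the transport cost is wanted within $\eps$. Later analyses of the same iteration gave $\tO(\eps^{-3})$ \cite{AWR} and $\tO(\eps^{-2})$ \cite{DGK} passes. Under log-concavity assumptions the count is essentially linear in the inverse diffusivity, which is sharp for Gaussians \cite{CDV,CCGT}. Other algorithms reach $\tO(\eps^{-1})$ for all data \cite{BJKS,JST,AJJST}. The exponent has stayed at $1$ since then, even for bipartite matching, where the costs are $0$ or $1$ \cite{AG,As}. To our knowledge, no smaller exponent was known with memory $n\cdot\mathrm{poly}(1/\eps,\log n)$. We lower it to $1/2$.

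The third subject, {\em finite metric spaces}, supplies the means. The slacks of the dual constraints found so far define a metric on the points. We use its entropy, a smooth relative of the ball-growing count of \cite{Awe}, as the barrier of a cutting-plane method in the spirit of \cite{Vai}. Several other ingredients are borrowed: Bourgain's embedding \cite{Bou,LLR}, filtering by sampling \cite{LMSV}, greedy vertex covers \cite{BE}, iterative reweighting \cite{Cla}, the first-order argument of optimal design \cite{KW}, and the function behind the pathwise form of Doob's $L\log L$ inequality \cite{ABPST}. The exponent $1/2$ was suggested by the step lengths in the interior point method of \cite{KLS}.

Section II reviews the three topics and states the main theorem. Section III bounds the number of passes, and Section IV bounds time and memory. Section V gives applications, one of which is proved in the Appendix.

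\section{Background}

\subsection{Optimal mass transport}
Let $X,Y$ be disjoint finite sets, $V=X\cup Y$ and $n=|V|$. Let $\mu,\nu$ be positive probability vectors on $X,Y$, and let $c:X\times Y\to[0,1]$. Kantorovich duality reads
\[
\OT(c):=\min_{\pi\in\Pi(\mu,\nu)}\sum_{x,y}c(x,y)\pi(x,y)
=\max\{\mu\cdot f+\nu\cdot g:\ f_x+g_y\le c(x,y)\ \ \forall x,y\},
\]
where $\Pi(\mu,\nu)$ is the set of couplings. Pairs $(f,g)$ that obey the constraints are called {\em feasible}. We often use a single vector $p\in\R^V$, with $p_x=f_x$ and $p_y=-g_y$, and write
\[
\val(p)=\sum_x\mu_xp_x-\sum_y\nu_yp_y .
\]
Some optimal $p$ lies in $[0,1]^V$. Indeed, at an optimum $p_x=\min_y(c(x,y)+p_y)$ and $p_y=\max_x(p_x-c(x,y))$, so it suffices to normalize $\min_yp_y=0$.

\subsection{Schr\"odinger bridges}
Given a positive kernel $q$, the Schr\"odinger system asks for $\hat\varphi,\varphi$ such that $\hat\varphi(x)q(x,y)\varphi(y)$ belongs to $\Pi(\mu,\nu)$. This coupling is the law of the end points of the bridge. Diffusivity $\theta$ corresponds to $q=\exp(-c/\theta)$. Finding the factors is the hard part. Once they are given, the coupling is easy to sample, and this will be our only access to $c$.

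\begin{definition}
A {\em sweep} takes $\theta>0$, $p\in\R^V$ and a set $U\subset V$ that meets both $X$ and $Y$. It returns $n$ independent pairs $(x,y)$, together with their costs, drawn from the law proportional to
\[
\exp\big((p_x-p_y-c(x,y))/\theta\big),\qquad x\in X\cap U,\ y\in Y\cap U .
\]
\end{definition}

By weighted reservoir sampling, a sweep takes one pass over the entries of $c$, in any order, and $O(n)$ numbers of memory. These are also the requirements of one step of the iteration in \cite{CGP}.

\subsection{Finite metric spaces}
Let $d$ be a metric on $V$, and let $v\in V$, $\rho>0$ and $h\in\R^V$. Define
\[
\Psi_v^\rho(d)=\log\sum_{z\in V}\exp\Big(-\frac{d(v,z)}\rho\Big),\qquad
P_v^\rho(z)=\exp\Big(-\frac{d(v,z)}\rho-\Psi_v^\rho(d)\Big),
\]
\[
a_v^\rho(h)=\sum_zP_v^\rho(z)\,|h_v-h_z| .
\]
Thus $P_v^\rho$ is a probability vector, a soft ball of radius $\rho$ around $v$. We call its log-volume $\Psi_v^\rho\in[0,\log n]$ the {\em entropy} of $d$ at $v$ and scale $\rho$. The number $a_v^\rho(h)$ is the mean oscillation of $h$ on the ball.

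The Shannon entropy of $P_v^\rho$ equals $\Psi_v^\rho+\sum_zP_v^\rho(z)d(v,z)/\rho$. Hence
\begin{equation}\label{eq:radius}
\sum_zP_v^\rho(z)\,d(v,z)\le\rho\log n .
\end{equation}
The triangle inequality gives
\begin{equation}\label{eq:ratio}
P_u^\rho\le\exp(2d(u,v)/\rho)\,P_v^\rho .
\end{equation}
Averaging $|h_u-h_v|\le|h_u-h_z|+|h_v-h_z|$ with respect to $P_u^\rho$, we obtain
\begin{equation}\label{eq:overlap}
d(u,v)\le\rho\quad\Longrightarrow\quad|h_u-h_v|\le8\big(a_u^\rho(h)+a_v^\rho(h)\big).
\end{equation}
If $\bar d$ is a second metric, with soft balls $\bar P_v^\rho$, the definition of relative entropy gives
\begin{equation}\label{eq:bregman}
\Psi_v^\rho(d)-\Psi_v^\rho(\bar d)=\frac1\rho\sum_z\bar P_v^\rho(z)\,(\bar d-d)(v,z)+\KL(\bar P_v^\rho\|P_v^\rho).
\end{equation}
We also need the following form of Bourgain's theorem.

\begin{theorem}[\cite{Bou,LLR}]\label{thm:bourgain}
There is an absolute constant $C_0\ge1$ such that every metric on $n$ points admits $O(\log^2n)$ functions $u_i$, each $1$-Lipschitz, with
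\[
\max_i|u_i(v)-u_i(z)|\ge \frac{d(v,z)}{C_0\log n}\qquad\text{for all }v,z.
\]
They are distances to random subsets, and one draw succeeds with probability at least $1/2$.
\end{theorem}

\subsection{How the three topics combine}

\begin{theorem}\label{thm:main}
There is a randomized algorithm with the following properties, for all $\mu,\nu$, all $c:X\times Y\to[0,1]$ and all $\eps\in(0,1/2)$. It accesses $c$ only through
\[
O\big(\eps^{-1/2}\log^{19}(n/\eps)\big)
\]
sweeps. With probability at least $1-\eps/n$, it returns a plan $\pi\in\Pi(\mu,\nu)$ supported on at most $n$ pairs, and a feasible $(f,g)$, such that
\[
\sum_{x,y}c(x,y)\pi(x,y)\le\mu\cdot f+\nu\cdot g+\eps .
\]
It stores $\tO(n\eps^{-1/2})$ numbers and performs a number of arithmetic operations polynomial in $n$ and $1/\eps$.
\end{theorem}

The exponent arises as follows. We produce dual vectors in epochs of $T$ rounds, in such a way that each single constraint is appreciably violated in only polylogarithmically many rounds of an epoch. Averaging them would leave an error of order $1/T$. The metric provides a second factor. Let $r$ be of order $1/T$, up to logarithms. A pair at distance more than $r$ has enough slack in the other rounds to pay for its violations. A pair at distance less than $r$ is violated only by amounts of order $r$, on average over the mass. The error is therefore $r/T\approx T^{-2}$.

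\section{Kantorovich duality redux}
We first treat a decision version of the problem. Put
\[
\tau=\eps/20,\qquad\Lambda=\log(n/\tau)\ge4 .
\]

\begin{proposition}\label{prop:decision}
Let $L\in[0,1]$. With $O(\Lambda^{18}\eps^{-1/2})$ sweeps, and with failure probability at most $\exp(-3\Lambda)$, one finds either a plan of cost less than $L$, or a feasible $(f,g)$ with $\mu\cdot f+\nu\cdot g\ge L-\eps$.
\end{proposition}

The {\em slack} of a pair $e=(x,y)$, with a small tolerance built in, is
\[
s_e(p)=c(x,y)+\tau-p_x+p_y .
\]
Let $H\subset X\times Y$ be a set of pairs whose costs are known, and put
\[
Q_H=\{p\in[0,1]^V:\ \val(p)\ge L-\tau,\ \ s_e(p)\ge0\ \ \forall e\in H\}.
\]
Let $c_H\ge c$ equal $c$ on $H$ and $1$ elsewhere. If $\OT(c_H)<L$, an optimal plan for $c_H$ answers the proposition. Otherwise $Q_H$ is nonempty.

Form an undirected graph from the pairs in $H$, an extra vertex $o$ with $p_o=0$, and an edge $\{v,o\}$ of slack $p_v$ for each $v\in V$. For $p\in Q_H$, give an edge of slack $s$ the length
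\[
\ell(s)=(s+\tau)^{1-1/\Lambda}.
\]
The {\em slack metric} $d_{H,p}$ is the resulting shortest-path distance on $V$. Since $s+\tau\in[\tau,3]$, we have
\begin{equation}\label{eq:ell}
\frac{s+\tau}2\le\ell(s)\le3(s+\tau),\qquad-\ell''(s)\ge\frac1{2\Lambda(s+\tau)} .
\end{equation}
Distances between distinct points lie in $[\tau/2,3]$. Let $\cR$ be the set of powers of two in $[\tau/4,8]$, and define
\[
\Psi_v(H,p)=\sum_{\rho\in\cR}\Psi_v^\rho(d_{H,p})\in[0,G],\qquad G=\Lambda|\cR|=O(\Lambda^2).
\]
Each distance is concave in $p$ and nonincreasing in $H$. Hence $\Psi_v$ is convex in $p$ and nondecreasing in $H$. Finally, set
\[
K=2^{14}\Lambda,\qquad K'=C_0\Lambda K,\qquad\eta=2^{-14}(K\Lambda)^{-2}.
\]

The key lemma concerns a pair whose slack is much smaller than its distance. Adding such a pair forces a definite gain in entropy at one of its two end points.

\begin{lemma}\label{lem:gain}
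Let $H\subset H'$, $p\in Q_H$, $p'\in Q_{H'}$ and $\bar p=(p+p')/2$. Put
\[
J_v=\Psi_v(H,p)+\Psi_v(H',p')-2\Psi_v(H,\bar p).
\]
Then $J_v\ge0$ for every $v$. If $e=(x,y)\in H'$ satisfies
\begin{equation}\label{eq:short}
s_e(p)+\tau<d_{H,p}(x,y)/K,
\end{equation}
then $J_x+J_y\ge\eta$.
\end{lemma}

\begin{IEEEproof}
Write $d=d_{H,p}$, $d'=d_{H',p'}$, $\bar d=d_{H,\bar p}$, and denote their soft balls by $P,P',\bar P$. Let $h=p'-p$.

Consider an edge of the graph of $H$, with slacks $s,s',\bar s$ at $p,p',\bar p$. Since $\max(s,s')+\tau\le2(\bar s+\tau)\le4\ell(\bar s)$, \eqref{eq:ell} gives
\[
2\ell(\bar s)-\ell(s)-\ell(s')\ge\frac{(s-s')^2}{32\Lambda\,\ell(\bar s)} .
\]
Here $|s-s'|$ is the absolute increment of $h$ along the edge. Sum along a $\bar d$-shortest path from $v$ to $z\ne v$, and apply the Cauchy--Schwarz inequality. This yields
\begin{equation}\label{eq:concave}
(2\bar d-d-d')(v,z)\ge\frac{(h_v-h_z)^2}{32\Lambda\,\bar d(v,z)} .
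\end{equation}
Let $J_v^\rho$ be the contribution of the scale $\rho$ to $J_v$, and let $\bar a_v^\rho$ be the mean oscillation for $\bar d$. We apply \eqref{eq:bregman} twice, then \eqref{eq:concave}, and then Cauchy--Schwarz together with \eqref{eq:radius}. The result is
\begin{equation}\label{eq:J}
J_v^\rho\ge\frac{\bar a_v^\rho(h)^2}{32\Lambda^2\rho^2}+\KL(\bar P_v^\rho\|P_v'^{\rho})\ge0 .
\end{equation}

Now assume \eqref{eq:short} and put $D=\bar d(x,y)$. By \eqref{eq:concave}, $d(x,y)\le2D$.

{\em Case 1: $|h_x-h_y|>D/K$.} Take $\rho\in\cR$ with $D\le\rho<2D$. By \eqref{eq:overlap},
\[
\bar a_x^\rho(h)^2+\bar a_y^\rho(h)^2\ge\frac{D^2}{128K^2}.
\]
The first term in \eqref{eq:J} then gives $J_x+J_y\ge\eta$.

{\em Case 2: $|h_x-h_y|\le D/K$.} Then $\tau\le s_e(p')+\tau\le3D/K$. Since $e\in H'$, it follows that $d'(x,y)\le9D/K$. Take $\rho\in\cR$ with $36D/K\le\rho<72D/K$, and let $I=\{z:\bar d(x,z)<D/2\}$. As $D\ge200\rho\Lambda$, Markov's inequality and \eqref{eq:radius} give
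\[
\bar P_x^\rho(I)\ge0.99,\qquad\bar P_y^\rho(I)\le0.01 .
\]
On the other hand $d'(x,y)\le\rho/4$, so \eqref{eq:ratio} gives
\[
P_x'^\rho(I)-P_y'^\rho(I)\le1-\exp(-1/2)<0.4 .
\]
Hence $|\bar P_v^\rho(I)-P_v'^\rho(I)|\ge0.29$ for $v=x$ or for $v=y$. By Pinsker's inequality, the second term in \eqref{eq:J} is then at least $0.16>\eta$.
\end{IEEEproof}

The next lemma is the only place where sweeps are used. It finds pairs of type \eqref{eq:short} whose end points meet every pair that is substantially of that type.

\begin{lemma}\label{lem:cover}
Let $p\in Q_H$ and $w\in(0,\infty)^V$, and let $C$ be any constant. With $O(\Lambda^5)$ sweeps one finds a set $E$ of at most $n$ pairs, positive numbers $(M_e)_{e\in E}$, and a set $S\subset V$ such that:
\begin{enumerate}
\item every $e\in E$ satisfies \eqref{eq:short};
\item $\sum_{e\ni v}M_e\le w_v$ for all $v$, with equality for $v\in S$;
\item with probability at least $1-\exp(-C\Lambda)$, every pair $e=(x,y)$ with $x,y\notin S$ satisfies
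\begin{equation}\label{eq:clean}
s_e(p)+2\tau\ge d_{H,p}(x,y)/K' .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Take functions $u_i$ from Theorem \ref{thm:bourgain} for $d_{H,p}$. A draw can be checked without access to $c$, and we allow $O(\Lambda)$ attempts. Each of the $O(\Lambda^2)$ vectors $\psi=p\pm u_i/K$ defines an {\em excess}
\[
\chi(e)=-\tau-s_e(\psi)\le2 .
\]
If $\chi(e)>0$ for some $\psi$, then \eqref{eq:short} holds. If $\chi(e)\le\tau$ for all $\psi$, then \eqref{eq:clean} holds.

Start with $E$ empty. At all times, $S$ is the set of vertices with equality in 2), and $U=V\setminus S$. To {\em process} a sampled pair $e$, check whether it has positive excess and both end points in $U$. If so, add it to $E$ with the largest $M_e$ that 2) permits. Each addition removes a vertex from $U$. So $|E|\le n$, and 1) and 2) always hold.

We treat the vectors $\psi$ one after another, and stop if $U$ contains no pair. Suppose that $\chi\le b$ on the pairs in $U$. We show how to reach $\chi\le b/2$. Put
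\[
\theta=\frac b{2\log(2n^2)},\qquad\Omega(U)=\sum_{e\subset U}\exp(\chi(e)/\theta)\le4n^6 .
\]
Make $C_1\Lambda$ sweeps with the data $(\theta,\psi,U)$, and process all the samples. They are drawn with probability proportional to $\exp(\chi/\theta)$.

Consider a fixed subset of $U$ whose pairs of positive excess contribute more than $\Omega(U)/4$. The probability that none of these pairs is sampled is at most $(3/4)^{C_1\Lambda n}$. There are at most $2^n$ subsets, and the new set $U'$ contains no sampled pair of positive excess. Each of the other pairs contributes at most $1$. Therefore, except with probability $2^n(3/4)^{C_1\Lambda n}$,
\[
\Omega(U')\le\Omega(U)/4+n^2 .
\]
After $O(\Lambda)$ repetitions $\Omega\le2n^2$, which implies $\chi\le b/2$ on $U$. After $O(\Lambda)$ such halvings, $\chi\le\tau$ on $U$. This persists, because $U$ only shrinks. The total is $O(\Lambda^5)$ sweeps, and a large constant $C_1$ gives 3).
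\end{IEEEproof}

We can now describe the iteration. Let $r\in\cR$ be the power of two in $[\sqrt\eps,2\sqrt\eps)$. Put
\[
A=30G,\qquad B=8G\Lambda/\eta=O(\Lambda^7),\qquad T=\lceil C_2\Lambda^{12}\eps^{-1/2}\rceil,
\]
where $C_2$ is a large absolute constant. Let $m_x=\mu_x+1/n$ and $m_y=\nu_y+1/n$, so that $\sum_vm_v=3$.

There are epochs $j=0,\dots,j_*$, with $j_*=\lceil\log_2(1/\tau)\rceil$, and each has $T$ rounds. Round $t$ starts with a set $H_t$ and produces $p_t\in Q_{H_t}$. Write $d_t=d_{H_t,p_t}$, and write $a_{v,t}$ for the mean oscillation $a_v^r$ of this metric. During epoch $j\ge1$, the {\em deformation} of $p$ at $v$ is
\begin{equation}\label{eq:zeta}
\zeta_v(p)=\frac1{rT}\sum_{t\in\text{epoch }j-1}a_{v,t}(p-p_t).
\end{equation}
During epoch $0$ we put $\zeta_v=0$. The function $\zeta_v$ is convex, and on $[0,1]^V$ it takes values in $[0,2/r]$.

We shall need to control the running maximum of each $\zeta_v(p_t)$. For this purpose define, for $Z\ge1$,
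\[
\Gamma(\zeta;Z)=\max_{Z'\ge Z}(\zeta\log Z'-Z').
\]
The maximum is attained at $Z'=\max(Z,\zeta)$. So $\Gamma$ is convex, nondecreasing and continuously differentiable in $\zeta$. For $\zeta,Z\le2/r$ we have
\begin{equation}\label{eq:Gamma}
\partial_\zeta\Gamma=\log\max(Z,\zeta)\in[0,\Lambda],\qquad\Gamma(\zeta;Z)\le\Lambda\zeta-Z .
\end{equation}

The set $H$ is initially empty and is never reset. At the start of each epoch we set $w=m$ and $Z_v=1$ for all $v$. Round $t$ has four steps.
\begin{enumerate}
\item[(a)] Let $p_t$ minimize over $Q_H$ the convex function
\[
\Phi(p)=\sum_vw_v\Psi_v(H,p)+\frac1{\Lambda A}\sum_vm_v\Gamma(\zeta_v(p);Z_v).
\]
\item[(b)] Apply Lemma \ref{lem:cover} to $p_t$ and $w$. The vertices of $S$ are said to be {\em marked} in this round.
\item[(c)] Add $E$ to $H$. Multiply $w_v$ by $1+\eta/(4G)$ for $v\in S$. Replace every $Z_v$ by $\max(Z_v,\zeta_v(p_t))$.
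\item[(d)] If $\OT(c_H)<L$, stop and return an optimal plan for $c_H$.
\end{enumerate}

\begin{lemma}\label{lem:epoch}
In every epoch that is completed without stopping, each vertex is marked at most $B$ times, and the final values $Z_v$ satisfy $\sum_vm_vZ_v\le7G\Lambda A$.
\end{lemma}

\begin{IEEEproof}
We prove this together with the following statement, by induction on the epoch: at the start of the epoch,
\begin{equation}\label{eq:inv}
\sum_vm_v\zeta_v(p)\le A\qquad\text{for all }p\in Q_H .
\end{equation}
This is trivial in epoch $0$. It persists during an epoch because $Q_H$ shrinks.

Number the rounds of the epoch $1,\dots,T$. Let $\Phi_t$ be the objective in round $t$, and let $W_t$ be the total weight $\sum_vw_v$ at that time. The index $T+1$ refers to the state after the last update, and $p_{T+1}$ minimizes $\Phi_{T+1}$ over $Q_{H_{T+1}}$.

{\em Step 1: updating $Z$ does not move the minimum.} Let $Z_v^+=\max(Z_v,\zeta_v(p_t))$, and let $\Phi_t^+$ be $\Phi_t$ with $Z$ replaced by $Z^+$. Clearly $\Phi_t^+(p_t)=\Phi_t(p_t)$. Fix $p\in Q_{H_t}$ and write $\Psi=\sum_vw_v\Psi_v(H_t,\cdot)$. Put
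\[
\gamma(\lambda)=\frac1{\Lambda A}\sum_vm_v\Gamma\big((1-\lambda)\zeta_v(p_t)+\lambda\zeta_v(p);Z_v\big).
\]
The function $(1-\lambda)\Psi(p_t)+\lambda\Psi(p)+\gamma(\lambda)$ majorizes $\Phi_t((1-\lambda)p_t+\lambda p)$, with equality at $\lambda=0$. Its derivative at $0$ is therefore nonnegative:
\begin{equation}\label{eq:first}
\Psi(p)-\Psi(p_t)+\frac1{\Lambda A}\sum_vm_v\big(\zeta_v(p)-\zeta_v(p_t)\big)\log Z_v^+\ge0 .
\end{equation}
Moreover $\Gamma(\zeta;Z_v^+)\ge\zeta\log Z_v^+-Z_v^+$, with equality at $\zeta=\zeta_v(p_t)$. Hence $\Phi_t^+(p)\ge\Phi_t(p_t)$.

{\em Step 2: the minimum grows.} Apply Step 1 at $\bar p=(p_t+p_{t+1})/2$, and let $J_v$ be as in Lemma \ref{lem:gain} for $(H_t,p_t)$ and $(H_{t+1},p_{t+1})$. The weights only increase, $\Psi_v\ge0$, and the $\Gamma$ term is convex. Therefore, with $w,E,S$ taken in round $t$,
\begin{align}
\Phi_{t+1}(p_{t+1})-\Phi_t(p_t)
&\ge\Phi_{t+1}(p_{t+1})+\Phi_t^+(p_t)-2\Phi_t^+(\bar p)\ \ge\ \sum_vw_vJ_v\nonumber\\
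&\ge\sum_{e=(x,y)\in E}M_e(J_x+J_y)\ \ge\ \frac\eta2\sum_{v\in S}w_v\ =\ 2G(W_{t+1}-W_t).\label{eq:grow}
\end{align}
The second line uses Lemma \ref{lem:gain} and parts 1) and 2) of Lemma \ref{lem:cover}.

We have $W_1=3$ and $\Phi_1\ge-1$. By \eqref{eq:Gamma} and \eqref{eq:inv},
\[
\Phi_t(p_t)\le GW_t+1-\frac1{\Lambda A}\sum_vm_vZ_v .
\]
Summing \eqref{eq:grow} gives, for every $t\le T+1$,
\begin{equation}\label{eq:budget}
GW_t+\frac1{\Lambda A}\sum_vm_vZ_v\le6G+2\le7G .
\end{equation}
This proves the bound on $Z$. It also shows that $W_t\le7$. Each weight starts above $1/n$, so it is multiplied at most $(8G/\eta)\log(7n)\le B$ times.

{\em Step 3: proof of \eqref{eq:inv} for the next epoch.} Let $p\in Q_{H_t}$, $h=p-p_t$ and $0\le\lambda<1/2$. By \eqref{eq:ell}, $\ell(s)+\ell(s')\ge|s-s'|/2$. With the concavity of $\ell$, this gives
\[
\ell((1-\lambda)s+\lambda s')\ge(1-2\lambda)\ell(s)+\tfrac\lambda2|s-s'| .
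\]
Summing along paths, we get
\[
d_{H_t,\,p_t+\lambda h}(v,z)\ge d^\lambda(v,z):=(1-2\lambda)d_t(v,z)+\tfrac\lambda2|h_v-h_z| .
\]
So $\sum_{v,\rho}w_v\Psi_v^\rho(d^\lambda)+\gamma(\lambda)$ majorizes $\Phi_t(p_t+\lambda h)$, with equality at $0$, and its derivative there is nonnegative. By \eqref{eq:radius}, the derivative of $\Psi_v^\rho(d^\lambda)$ at $0$ is at most $2\Lambda-a_v^\rho(h)/(2\rho)$. By \eqref{eq:Gamma} and \eqref{eq:inv}, $\gamma'(0)\le1$. Keeping the oscillation term only for $\rho=r$, and using $w\ge m$, we find
\begin{equation}\label{eq:second}
\frac1r\sum_vm_v\,a_{v,t}(p-p_t)\le4GW_t+2\le28G+2\le A .
\end{equation}
The average of \eqref{eq:second} over $t=1,\dots,T$ is \eqref{eq:inv} for the next epoch.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition \ref{prop:decision}]
There are $O(\Lambda T)$ rounds, hence $O(\Lambda^{18}\eps^{-1/2})$ sweeps. For $C$ large, part 3) of Lemma \ref{lem:cover} holds in all rounds with the stated probability. Assume that it does, and that the iteration never stops. We construct $(f,g)$.

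Fix any pair $e=(x,y)\in X\times Y$ and put $\sigma(p)=s_e(p)+2\tau$. Call a round {\em clean} if neither $x$ nor $y$ is marked. In a clean round, $\sigma(p_t)\ge d_t(x,y)/K'\ge0$ by \eqref{eq:clean}. By Lemma \ref{lem:epoch}, each epoch has at most $2B$ other rounds, and in those $\sigma(p_t)\ge-1$.

Let $\sigma_j^+$ and $\sigma_j^-$ be the averages over epoch $j$ of the positive and negative parts of $\sigma(p_t)$. Then $\sigma_j^-\le2B/T$. Let $Z_v^j$ be the final value of $Z_v$ in epoch $j$, and put $b_v^j=64BrZ_v^j/T$. We claim that
\begin{equation}\label{eq:claim}
\sigma_j^-\le\tfrac12\sigma_{j-1}^++b_x^j+b_y^j\qquad(j\ge1).
\end{equation}
For $C_2$ large, $T\ge16BK'/r\ge4B$. So epoch $j-1$ has at least $T/2$ clean rounds, and one of the following two cases occurs.

{\em At least $T/4$ of these rounds have $d_t(x,y)>r$.} Then
\[
\sigma_{j-1}^+\ge\frac r{4K'}\ge\frac{4B}T\ge2\sigma_j^- .
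\]

{\em At least $T/4$ of these rounds have $d_t(x,y)\le r$.} For such a round $t$ and any $p$, \eqref{eq:overlap} gives
\[
-\sigma(p)\le\sigma(p_t)-\sigma(p)\le8\big(a_{x,t}(p-p_t)+a_{y,t}(p-p_t)\big).
\]
Averaging over these rounds and using \eqref{eq:zeta}, we get $-\sigma(p)\le32r(\zeta_x(p)+\zeta_y(p))$. At each iterate of epoch $j$, the right side is at most $32r(Z_x^j+Z_y^j)$. At most $2B$ of those iterates have $\sigma<0$. Hence $\sigma_j^-\le b_x^j+b_y^j$, and \eqref{eq:claim} is proved.

Now put $\omega_j=2^j/(2^{j_*+1}-1)$. These weights sum to $1$, and $\omega_0\le\tau$. Define
\[
\hat p=\sum_{j=0}^{j_*}\frac{\omega_j}T\sum_{t\in\text{epoch }j}p_t,\qquad b_v=\sum_{j=1}^{j_*}\omega_jb_v^j .
\]
Neither depends on the pair $e$. Since $\omega_j/2=\omega_{j-1}$, \eqref{eq:claim} yields
\[
\sigma(\hat p)=\sum_j\omega_j(\sigma_j^+-\sigma_j^-)\ge-\tau-b_x-b_y .
\]
This holds for every pair. Therefore
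\[
f_x=\hat p_x-b_x-4\tau,\qquad g_y=-\hat p_y-b_y
\]
is feasible. By Lemma \ref{lem:epoch},
\[
\sum_vm_vb_v\le\frac{448\,BG\Lambda A\,r}T=O\Big(\frac{\Lambda^{12}\sqrt\eps}T\Big),
\]
which is at most $\eps/2$ for $C_2$ large. Finally, $\val(\hat p)\ge L-\tau$, so
\[
\mu\cdot f+\nu\cdot g\ge L-5\tau-\eps/2\ge L-\eps .
\]
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
Keep a plan with an upper bound on its cost, and a feasible pair with its value. Start from any plan supported on at most $n$ pairs, with upper bound $1$, and from $f=g=0$. Apply Proposition \ref{prop:decision} with $L$ halfway between the two numbers. A gap $u$ is replaced by at most $u/2+\eps$, so $O(\Lambda)$ applications bring it below $3\eps$. Running this with $\eps/3$ gives the stated accuracy, probability and number of sweeps. The claims on support, time and memory are proved in the next section.
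\end{IEEEproof}

\section{Computational algorithm}
We count real numbers and arithmetic operations on them, including $\exp$ and $\log$.

{\em Storage.} Each round adds at most $n$ pairs to $H$ and produces one vector $p_t$. We keep these, with the round in which each pair entered. This takes $\tO(nT)$ numbers. The metrics $d_t$ are not stored. The value of $\Phi$ and a subgradient are recomputed when needed, by shortest-path computations from one vertex at a time.

{\em Step (d).} This is a minimum-cost flow problem on $H$ together with one hub, through which any pair is joined at cost $1$. It is solved in polynomial time and linear space. A basic solution uses at most $n$ arcs. Pairing the flow into and out of the hub greedily gives a plan supported on at most $n$ pairs.

{\em Step (a).} It is enough to find a point of $Q_H$ that is optimal within some $\xi$ with $1/\xi$ polynomial in $n/\eps$. Indeed, minimality of $p_t$ was used only to obtain \eqref{eq:first} and \eqref{eq:second}. In both places it gave the sign of the derivative at $0$ of a majorant, and the derivative of that majorant is $O(G\tau^{-2})$-Lipschitz. For a $\xi$-minimizer the derivative at $0$ is still at least $-O(\sqrt{\xi G}/\tau)$. We choose $\xi$ so that this is at least $-1/(2T)$. The total loss is then at most $1$ in \eqref{eq:budget} and in \eqref{eq:second}, and the last inequality in each has room for it.

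Such a point can be found with little memory. Since $\OT(c_H)\ge L$, there is a dual solution $p^\circ\in[0,1]^V$ for $c_H$ with $\val(p^\circ)\ge L$. Then $Q_H$ contains the cube of half-side $\tau/4$ centered at $(1-\tau/2)p^\circ+(\tau/4)\mathbf 1$. The function $\Phi$ is convex and polynomially bounded. So its $\xi$-minimizers in $Q_H$ contain a Euclidean ball of a known, inverse polynomial radius $\xi'$.

At any point that is not such a minimizer, either a violated constraint or a subgradient separates the point from this ball. A step of length $\xi'$ in the corresponding direction lowers the squared distance to the center of the ball by at least $\xi'^2$. Hence, after polynomially many steps, the best point of $Q_H$ seen so far is a $\xi$-minimizer. This completes the proof of Theorem \ref{thm:main}.

\section{Examples}

\subsection{Displacement interpolation}
Let $X$ and $Y$ label points of a Euclidean set of diameter at most $1$, and let $c(x,y)=\|x-y\|^2$. Moving the atoms of $\pi$ along straight lines gives measures $\mu_t=((1-t)x+ty)_\sharp\pi$, each with at most $n$ atoms. They join $\mu$ to $\nu$ exactly and satisfy
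\[
W_2(\mu_s,\mu_t)^2\le(t-s)^2\big(W_2(\mu,\nu)^2+\eps\big).
\]
Thus $\tO(\eps^{-1/2})$ sweeps give a curve whose action is within $\eps$ of that of a geodesic. The bound involves neither the dimension nor any regularity of the marginals.

\subsection{Matching in a stream}
\begin{corollary}
Let the edges of a bipartite graph with $N$ vertices on each side arrive in a stream, in arbitrary order. With high probability, $\tO(\eps^{-1/2})$ passes and memory $\tO(N\eps^{-1/2})$ suffice to find a matching whose size is within $\eps N$ of the maximum.
\end{corollary}

\begin{IEEEproof}
Take uniform marginals, with $c=0$ on the edges and $c=1$ elsewhere. Pairs of cost $1$ can be left out of the sweeps, because every $p\in[0,1]^V$ satisfies their constraints. The maximum size of a matching is $N(1-\OT(c))$. Theorem \ref{thm:main} gives a fractional matching on stored edges whose size is within $\eps N$ of this. Its support contains a matching at least as large.
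\end{IEEEproof}

\subsection{The Schr\"odinger system}
Let $q:X\times Y\to[\alpha,\beta]$ with $\alpha>0$, and put $\Delta=1+\log(\beta/\alpha)$. Let $\pi^*\in\Pi(\mu,\nu)$ be the Schr\"odinger coupling.

\begin{theorem}\label{thm:schrodinger}
Let $\delta\in(0,1)$. With $\tO(\sqrt{\Delta/\delta})$ passes over $q$ and memory $\tO(n(\Delta/\delta)^{5/2})$, one finds positive $\hat\varphi,\varphi$ such that $\pi=\hat\varphi q\varphi$ has first marginal $\mu$ and, with probability at least $9/10$,
\[
\KL(\pi^*\|\pi)\le\delta .
\]
\end{theorem}

The proof is in the Appendix. For fixed $\delta$, the contraction ratio of \cite{CGP} gives a number of passes exponential in $\Delta$. The bounds of \cite{DGK,GN} are quadratic in $\Delta$, and the Newton methods of \cite{CMTV,ALOW} take $\tO(\Delta)$ steps. The last of these depend only polylogarithmically on $\delta$, so Theorem \ref{thm:schrodinger} is an improvement in the range $\delta\gg1/\Delta$.

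\section{Concluding remarks}
We have shown that $\tO(\eps^{-1/2})$ batches of $n$ particles, each drawn from a Schr\"odinger bridge, determine an $\eps$-optimal transport plan. The usual iterations retain only the current potentials and a few auxiliary vectors. Here the sampled pairs are retained too, and the metric they generate shows which groups of points must move together.

The result concerns the number of passes and is not yet a practical method. We did not try to reduce the power of the logarithm, and the work between passes is a large polynomial. When the whole table fits in memory, the theorem does not improve on known running times. Three questions remain open: whether the memory can be reduced to $\tO(n)$, whether products with the kernel can replace sampling, and whether the exponent $1/2$ is optimal.

\section{Appendix}
\begin{IEEEproof}[Proof of Theorem \ref{thm:schrodinger}]
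We use the known representation of entropic transport as transport with Gumbel noise in the cost; see \cite{TSK}. Scale $q$ so that $\beta=1$. For $g\in\R^Y$, let $\pi_g=\hat\varphi q\varphi$, where $\varphi=\exp g$ and $\hat\varphi$ makes the first marginal equal to $\mu$. Put
\[
F(g)=\nu\cdot g-\sum_x\mu_x\log\sum_yq(x,y)\exp g_y .
\]
If $\pi^*=\pi_{g^*}$, direct substitution gives $\KL(\pi^*\|\pi_g)=F(g^*)-F(g)$.

For independent centered Gumbel variables $\gamma_y$ and any $u\in\R^Y$,
\begin{equation}\label{eq:gumbel}
\mathbb E\max_y(u_y+\gamma_y)=\log\sum_y\exp u_y .
\end{equation}
We modify the noise twice so that it can be stored.

First, replace each $\gamma_y$ by a function of $O(\log(n/\delta))$ random bits that is bounded by $R_0=O(\log(n/\delta))$ and is within $\delta/(20n)$ of $\gamma_y$ in $L^1$. This changes the left side of \eqref{eq:gumbel} by at most $\delta/20$. Put $R=\Delta+2R_0+\log(20n/\delta)$.

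Second, make these variables only $k$-wise independent. By \cite{EGLNV}, the probability of an intersection of $k$-wise independent events differs from the product of their probabilities by at most $2^{-\Omega(k)}$. This applies to the events $\{\max_y(u_y+\gamma_y)\le t\}$. For $u_y=\log q(x,y)+g_y$ with $g\in[-R,0]^Y$, the maximum lies in an interval of length $2R$. So with $k=O(\log(R/\delta))$ the expectation changes by at most a further $\delta/20$. A whole noise vector is now described by $\tO(1)$ bits.

Draw $N=\tO(nR^2/\delta^2)$ independent pairs $(x_i,\gamma^i)$, with $x_i\sim\mu$ and $\gamma^i$ an independent noise vector. Put
\[
\tilde c(i,y)=-\log q(x_i,y)-\gamma^i_y,\qquad
F_N(g)=\nu\cdot g+\frac1N\sum_i\min_y\big(\tilde c(i,y)-g_y\big).
\]
Both $F$ and $F_N$ are $2$-Lipschitz in the maximum norm. Hoeffding's inequality on a net therefore shows that, with probability at least $0.99$,
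\[
|F_N-F|\le\delta/5\quad\text{on }[-R,0]^Y .
\]

The function $F_N$ is the dual objective, maximized over the first potential, for transport from the uniform measure on $\{1,\dots,N\}$ to $\nu$ with cost $\tilde c$. This cost ranges over an interval of length at most $R$. A sweep for it takes one pass over $q$: on reading $q(x,y)$, we generate the entries with $x_i=x$. After rescaling the cost, Theorem \ref{thm:main} with $\eps=\delta/(4R)$ gives $g$ with $F_N(g)\ge\max F_N-\delta/4$, within the stated passes and memory.

Normalize $\max g=0$, and raise all entries below $-R$ to $-R$. This changes none of the minima, so it does not decrease $F_N$. The same operation on $g^*$ decreases $F$ by at most $n\exp(\Delta-R)\le\delta/20$. Hence
\[
F(g^*)-F(g)\le\frac\delta{20}+\frac{2\delta}5+\frac\delta4<\delta .
\]
One further pass computes $\hat\varphi$.
\end{IEEEproof}

\end{document}
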